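\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Gg}{\mathcal G_\gamma}
\newcommand{\Kg}{\mathcal K_\gamma}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\ord}{ord}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\newcommand{\fine}{\hfill$\Box$\medskip}

\begin{document}

\title[Non-existence of smooth families of periodic solutions]
{Non-existence of smooth families of periodic solutions of the equation $v_{tt}-v_{xx}+mv+f(v)=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 1D Klein-Gordon equation with Dirichlet boundary conditions and an arbitrary odd analytic nonlinearity with non-zero cubic term. Small periodic solutions are known to exist for Cantor sets of frequencies. We prove that, for all but countably many masses $m>0$, no normal mode can be continued to a $C^1$ curve of periodic solutions, and the Lindstedt series of every mode has radius of convergence zero. This holds in particular for $f(v)=\pm v^3$.
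\end{abstract}

\maketitle

\section{Introduction}

We study\footnote{\emph{Keywords:} Klein-Gordon equation, periodic solutions, Lyapunov Center Theorem, Lindstedt series, small divisors. \emph{2020 MSC:} 35B10, 35L71, 37K55.}
the small time-periodic solutions of
\begin{equation}\label{kg}
\begin{cases}
v_{tt}-v_{xx}+mv+f(v)=0\\
v(t,0)=v(t,\pi)=0,
\end{cases}
\end{equation}
where $m>0$ and $f(v)=f_3v^3+f_5v^5+\dots$ is real, odd and analytic near $v=0$, with $f_3\neq0$.

The linearized problem has the normal modes $\cos(\omega_nt)\sin nx$, $\omega_n=\sqrt{n^2+m}$. If $m$ is irrational, no other linear frequency is an integer multiple of $\omega_n$. In finite dimension, the Lyapunov Center Theorem would then continue each mode to an analytic family of periodic solutions
\[
v=s\cos(\omega t)\sin nx+\mathcal O(s^3),\qquad \omega^2=\omega_n^2+\tfrac9{16}f_3s^2+\mathcal O(s^4).
\]
For \eqref{kg} this expansion, the Lindstedt series, can be computed to all orders, but it contains small divisors. Its use for wave equations goes back to Keller and Ting \cite{KT}.

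True periodic solutions were constructed by Craig and Wayne \cite{CW} with a Newton scheme, by Bobenko and Kuksin \cite{BK} and P\"oschel \cite{Po} with KAM theory, by Bambusi \cite{Bam} with a contraction argument, and by Gentile and Mastropietro \cite{GM} with a resummed series. For $m=0$ see \cite{BB}, \cite{GMP}. These theorems give solutions for a Cantor set of frequencies, and do not decide whether the holes are necessary. For the sine-Gordon equation they are not. For $m=0$, $f=\pm v^3$, Ficek and Maliborski \cite{FM} find numerically many branches along the family, and they expect the series to diverge. To our knowledge, neither the divergence nor the absence of a smooth family has been proved, for typical masses, for any given $f$.

We prove both, for every $f$ as above. \emph{Outside a countable set of masses, no normal mode of \eqref{kg} is tangent to a $C^1$ curve of periodic solutions, and all the Lindstedt series diverge}, see Theorem 2 (section 7). This follows from a local statement: arbitrarily close to each mode there are periodic solutions through which no Lipschitz arc of solutions, parametrized by the frequency, can pass, see Theorem 1 (end of section 6). The sine-Gordon equation shows that exceptional masses can occur.

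In section 3 we solve the equation for strongly non-resonant frequencies, real or complex, by contraction, as in \cite{Bam}. As in section 4 of \cite{Bal}, the size of the nonlinearity is allowed to vary independently of the divisors. The frequencies that we need are constructed in Appendix B.

The Taylor coefficients of this solution are rational functions of $\omega^2$. In section 4 we prove that their poles are dense. This is the analogue of the density of Poincar\'e's secular set \cite{Poi}. Since $f$ is given, we cannot obtain it by perturbing $f$, and we have to exclude cancellations at arbitrarily high order. We do this by reduction modulo a large prime. Only the cubic term survives the reduction (Appendix A), and the residue is then given by a solvable linear ODE.

In section 5 we show that a Lipschitz arc of solutions extends holomorphically to complex frequencies. Hence certain Cauchy integrals vanish, on circles which cross the real axis at non-resonant points. Such contours are classical in the theory of Borel's monogenic functions, see \cite{MS}. In section 6 we observe that these integrals are holomorphic in the mass, and that the poles prevent them from vanishing identically. This is why the exceptional set is countable.

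Related results are known in other settings. P\'erez-Marco \cite{PM}, developing an idea of Ilyashenko, proved a dichotomy between convergence for all parameters and divergence outside a set of zero capacity. There the divisors are fixed, whereas here they move with $m$. The real axis is shown to be a natural boundary for the invariant curves of twist maps in \cite{CMS}. For the non-persistence of breather families on the line see \cite{De}.

\section{The functional setting}

We write $v(t,x)=V(\omega t,x)$, with $V$ of period $2\pi$ in time, and we extend $V$ to an odd $2\pi$-periodic function of $x$. With $\lambda=\omega^2$, problem \eqref{kg} becomes
\begin{equation}\label{V}
\lambda V_{tt}-V_{xx}+mV+f(V)=0\qquad\text{on }\T^2,
\end{equation}
understood in the sense of distributions.

We fix $n\ge1$ and set $e_n=\cos t\,\sin nx$. Let $X^s$ be the space of the complex-valued $u\in H^s(\T^2)$ which are odd in $x$ and orthogonal to $\sin t\,\sin nx$, with the Sobolev norm $\|\cdot\|_s$. For a real solution, the orthogonality condition only fixes the origin of time. We denote by $\Pi$ the projection which deletes the component along $\sin t\,\sin nx$.

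We put
\[
\e=\lambda-n^2-m,\qquad V=\sqrt{\e/f_3}\;u,\qquad
g(\e,u)=\sum_{M\ge3\text{ odd}}g_M\,\e^{\frac{M-3}2}u^M,
\]
where $g_M=f_Mf_3^{-(M-1)/2}$, so that $g(0,u)=u^3$. For $\e\ne0$, a small solution $V\in X^1\cap L^\infty$ of \eqref{V} gives a solution of
\begin{equation}\label{F}
F(\lambda,u):=\lambda u_{tt}-u_{xx}+mu+\e\,\Pi g(\e,u)=0 .
\end{equation}
We consider \eqref{F} also for complex $\lambda$ and $m$. Its linear part is $-D_\lambda-\e$, where $D_\lambda$ multiplies $e^{ilt}\sin jx$ by
\[
d_\lambda(l,j)=\lambda(l^2-1)-j^2+n^2 .
\]
For $\gamma\in(0,1]$ we define the non-resonant sets
\begin{align*}
\Kg&=\big\{\lambda\in\C:\ |d_\lambda(l,j)|\ge\gamma\ \ \forall\, l\ge0,\ j\ge1,\ (l,j)\ne(1,n)\big\},\\
\Gg&=\Kg\cap(n^2,\infty).
\end{align*}

\section{Lyapunov-Schmidt reduction}

Let $\Pi_Q$ be the orthogonal projection on $\C e_n$, and let $\Pi_P=\Pi-\Pi_Q$. For $\lambda\in\Kg$ the operator $D_\lambda^{-1}\Pi_P$ has norm at most $1/\gamma$ on every $X^s$. If $\e\ne0$, equation \eqref{F} is equivalent to
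\begin{equation}\label{LS}
\begin{aligned}
0&=\Pi_Q[g(\e,u)-u] &&[Q\text{\emph{-equation}}]\\
\Pi_Pu&=\e D_\lambda^{-1}\Pi_P[g(\e,u)-u]. \qquad&&[P\text{\emph{-equation}}]
\end{aligned}
\end{equation}
The mass does not appear in \eqref{LS}, and we regard $\lambda$ and $\e$ as independent parameters. Since $\Pi_Qe_n^3=\frac9{16}e_n$, the function $u_0=\frac43e_n$ solves \eqref{LS} for $\e=0$.

\head{Lemma 1.} \emph{There exist $\rho\in(0,\frac12)$ and $c_0>0$, depending only on $f$ and $n$, such that for $\gamma\in(0,1]$, $\lambda\in\Kg$ and $\e\in\C$, $|\e|<c_0\gamma$, the following holds.}

(i) \emph{System \eqref{LS} has exactly one solution $W(\lambda,\e)\in X^0$ with $\|W-u_0\|_{L^\infty}\le\rho$. It belongs to $X^3$ and is holomorphic in $\e$.}

(ii) \emph{The linearization of \eqref{LS} at $W(\lambda,\e)$ is injective on $X^0$.}

(iii) \emph{$\|W(\lambda,\e)-W(\lambda',\e')\|_1\le C_\gamma(|\lambda-\lambda'|+|\e-\e'|)$ for any two such pairs.}

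\step{Proof.} Adding the two equations, we write \eqref{LS} as $A(u-u_0)=\mathcal R(u)$, where
\begin{align*}
Ah&=\Pi_Q[(3u_0^2-1)h]+\Pi_Ph,\\
\mathcal R(u)&=-\Pi_Q[g(\e,u)-u_0^3-3u_0^2(u-u_0)]+\e D_\lambda^{-1}\Pi_P[g(\e,u)-u].
\end{align*}
The operator $A$ is triangular and $Ae_n=2e_n$, so it is invertible on every $X^s$. Since $H^3(\T^2)$ is an algebra which acts on $H^1(\T^2)$ by multiplication, we have $\|\mathcal R(u_0)\|_3\le Cc_0$ and
\begin{equation}\label{contr}
\|\mathcal R(u)-\mathcal R(u')\|_s\le C(\rho+c_0)\|u-u'\|_s
\end{equation}
for $s=1,3$ on the ball $\|u-u_0\|_3\le\rho$. The same bound holds for $s=0$ on the set $\|u-u_0\|_{L^\infty}\le\rho$, and also for the linearization of $\mathcal R$.

We fix $\rho$ small, and then $c_0$ much smaller. We also require $g$ to be holomorphic and bounded for $|\e|<2c_0$, $|u|<4$. The contraction principle in $X^3$ gives a solution, holomorphic in $\e$, with $\|W-u_0\|_3\le Cc_0$. The case $s=0$ gives uniqueness and (ii). The case $s=1$ gives (iii), because $(D_\lambda^{-1}-D_{\lambda'}^{-1})\Pi_P:X^3\to X^1$ has norm at most $\gamma^{-2}|\lambda-\lambda'|$. \fine

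We expand
\begin{equation}\label{taylor}
W(\lambda,\e)=\sum_{\nu\ge0}\e^\nu u_\nu(\lambda).
\end{equation}
At order $\nu\ge 1$ the $P$-equation determines $\Pi_Pu_\nu$, and then the $Q$-equation determines $\Pi_Qu_\nu$. By induction, $u_\nu$ is even in $t$ and is a combination of the functions $e^{i(lt+jx)}$ with
\[
l\text{ odd},\qquad |l|\le2\nu+1,\qquad |j|\le(2\nu+1)n .
\]
Its coefficients are rational functions of $\lambda$, independent of $\gamma$. Their poles can only be zeros of the $d_\lambda(l,j)$, which are rational numbers.

\section{The poles of the coefficients}

The terms of $u_\nu$ with $j=(2\nu+1)n$ form a homogeneous polynomial of degree $2\nu+1$ in $z=e^{i(nx+t)}$, $w=e^{i(nx-t)}$. Let $Y=\frac1{3i}(z+w)+\dots$ be the formal sum of these polynomials. We denote by $[\,\cdot\,]_{ab}$ the coefficient of $z^aw^b$.

At order $\nu\ge1$ of the $P$-equation, the frequency $j=(2\nu+1)n$ can be reached only by products of terms of $Y$, and it is not reached by the term $\e u$. Hence
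\[
d_\lambda\big(a-b,(a+b)n\big)\,[Y]_{ab}=\Big[\sum_Mg_MY^M\Big]_{ab},\qquad a+b\ge3 .
\]
We divide $Y$ by $\sqrt8\,n$, rescale $z,w$ by a constant, and set $\mu=\lambda/n^2$. We obtain an odd formal series $c=\sum c_{ab}(\mu)z^aw^b=z+w+\dots$ which satisfies
\begin{equation}\label{rec}
\Delta_\mu(a,b)\,c_{ab}=[G(c)]_{ab},
\end{equation}
where
\[
\Delta_\mu(a,b)=\mu\big((a-b)^2-1\big)-\big((a+b)^2-1\big),\qquad G(c)=8c^3+G_5c^5+\dots
\]
The real numbers $G_M=(8n^2)^{(M-1)/2}n^{-2}g_M$ do not depend on $\mu$. Each $c_{ab}(\lambda/n^2)$ is a non-zero constant multiple of a Fourier coefficient of some $u_\nu(\lambda)$. For $|a-b|\ge3$ the divisor $\Delta_\mu(a,b)$ vanishes at
\[
\mu_{ab}=\frac{(a+b)^2-1}{(a-b)^2-1}.
\]

We use valuations $\ord:\mathbb K\to\Q\cup\{\infty\}$ of the field $\mathbb K=\Q(G_5,G_7,\dots)$, with $\ord p=1$ for a prime $p$. An element is called integral if its order is non-negative, and a unit if its order is zero. The sign $\equiv$ denotes equality in the residue field, which has characteristic $p$.

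\head{Lemma 2.} \emph{Every non-empty open interval $J\subset(1,\infty)$ contains a pole of some $c_{ab}$. Hence the poles of the functions $u_\nu$ are dense in $(n^2,\infty)$.}

\step{Proof.} Suppose that $J$ contains no pole.

\step{Step 1. Choice of the resonance.} We take $\xi=\alpha/q\in(0,1)$, with $\alpha$ odd and $q$ a power of $2$, such that $\big(\frac{1+\xi}{1-\xi}\big)^2\in J$. By Dirichlet's theorem there are arbitrarily large primes $p$ such that $2q$ divides $\alpha p+1$. We put
\[
b=(\alpha p+1)/q .
\]
Then $b$ is even and $bq\equiv1$. For large $p$ we have $q<b<p-q$ and $\mu_{pb}\in J$. By Proposition A (Appendix A), there is a valuation such that
\begin{equation}\label{small}
\ord G_M>-\frac{M-3}2\qquad\text{for }5\le M\le p+b .
\end{equation}
If $f$ is a pure cube, these $G_M$ are zero and Appendix A is not needed.

\step{Step 2. The divisors.} We fix $\mu=\mu_{pb}$. The number $\kappa=\mu-1=4pb/((p-b)^2-1)$ has order $1$, and $\Delta_\mu=\kappa\tilde\Delta$ with
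\[
\tilde\Delta(a',b')=a'^2+b'^2-1-\frac{p^2+b^2-1}{pb}\,a'b' .
\]
Let $0\le a'\le p$, $0\le b'\le b$, with $a'+b'$ odd and $3\le a'+b'<p+b$. There are three cases.

Case 1: $a'b'=0$. Then $\tilde\Delta=(a'+b')^2-1$ is a unit, since $a'+b'\pm1$ are even numbers in $(0,2p)$.

Case 2: $0<a'<p$, $b'>0$. Then $\ord\tilde\Delta=-1$.

Case 3: $a'=p$. Then $\tilde\Delta=(b'-b)\big(b'-\frac{p^2-1}b\big)\equiv(b'-b)(b'+q)$, which is a unit.

In particular none of these divisors is zero. The numbers $\tilde c_{a'b'}=\kappa^{(a'+b'-1)/2}c_{a'b'}(\mu_{pb})$ satisfy
\[
\tilde\Delta(a',b')\,\tilde c_{a'b'}=[\tilde G(\tilde c)]_{a'b'},\qquad
\tilde G(\tilde c)=\sum_{M\le p+b}\kappa^{\frac{M-3}2}G_M\,\tilde c^M .
\]
By \eqref{small}, $\tilde G$ has integral coefficients and $\tilde G(\tilde c)\equiv8\tilde c^3$. By induction all these $\tilde c_{a'b'}$ are integral. The number $R=[\tilde G(\tilde c)]_{pb}$ depends only on them. If $R\not\equiv0$, then \eqref{rec} shows that $c_{pb}$ has a pole at $\mu_{pb}\in J$, a contradiction.

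\step{Step 3. The reduced equation.} From now on we compute in the residue field. Let $\theta=w\,d/dw$ and
\[
\sigma(w)=\frac w{1-w^2},\qquad\text{so that}\qquad\theta^2\sigma-\sigma=8\sigma^3 .
\]
The coefficients of Case 1 are therefore those of $\sigma(z)$ and $\sigma(w)$. The coefficients of Case 2 vanish. Put $y(w)=\sum_{b'<b}\tilde c_{pb'}w^{b'}$. Modulo $z^{p+1}$, $w^{b+1}$ and $z^pw^b$ we have
\[
\tilde c\equiv\sigma(z)+\sigma(w)+z^p\big(y(w)-1\big).
\]
The coefficients of $z^p$ in $\sigma(z)$, $\sigma(z)^2$, $8\sigma(z)^3$ are $1$, $0$, $p^2-1$. So the coefficient of $z^p$ in $8\tilde c^3$ is $-1+24\sigma(w)^2y(w)$, up to the order $w^b$ included. By Case 3,
\begin{equation}\label{ode}
(\theta-b)(\theta+q)\,y-24\sigma^2y\equiv-1-Rw^b+\mathcal O(w^{b+1}).
\end{equation}

\step{Step 4. The residue.} Let
\[
T=\frac{w^2+1}{w^2-1},\qquad\tau=\frac{b+q}2,\qquad\psi=3T^2+3\tau T+\tau^2-1 .
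\]
From $\theta T=1-T^2=-4\sigma^2$ we get
\[
\theta\psi=(1-T^2)(6T+3\tau),\qquad\theta^2\psi=(1-T^2)(6-18T^2-6\tau T),
\]
and so $\theta(\theta-2\tau)\psi=24\sigma^2\psi$. This means that $w^{-b}\psi$ is annihilated by $(\theta+b)(\theta-q)-24\sigma^2$. This operator is the adjoint of the one in \eqref{ode}, for the pairing given by the constant term of a product of Laurent series.

We multiply \eqref{ode} by $w^{-b}\psi$ and take the constant term. Since $T=-1-2\sum_{k\ge1}w^{2k}$ and $T^2=1+4\sum_{k\ge1}kw^{2k}$, the coefficient of $w^b$ in $\psi$ is $6b-6\tau=3(b-q)$. Thus
\[
3(b-q)+R\,\psi(0)\equiv0 .
\]
As $0<b-q<p$, we conclude that $R\not\equiv0$. \fine

\noindent\textbf{\emph{Remark.}} In characteristic zero, the function $\sigma$ and the solvable potential $24\sigma^2$ were used by Brown \cite{Br} and Voloshin \cite{Vo} to sum threshold amplitudes in the $\phi^4$ theory.

\section{Lipschitz arcs of solutions}

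In this section $m>0$ is fixed, and $\lambda_0$ satisfies
\begin{equation}\label{l0}
\lambda_0\in\Gg,\qquad0<|\lambda_0-n^2-m|<\tfrac12c_0\gamma .
\end{equation}
An \emph{arc at $\lambda_0$} is a Lipschitz map $\lambda\mapsto u(\lambda)\in X^1$, defined on a real neighborhood of $\lambda_0$, such that each $u(\lambda)$ is a real-valued solution of \eqref{F} with $\|u(\lambda)-u_0\|_{L^\infty}\le\rho$. In particular $\|u(\lambda)\|_{L^\infty}\le2$.

\head{Lemma 3.} \emph{Let $u$ be an arc at $\lambda_0$. For every large $K$ there exists $r>0$ such that $u$ extends to a holomorphic map $U$ from the disc $|\zeta-\lambda_0|<r$ to $L^4(\T^2)$. For $\zeta=\lambda+i\eta$ in this disc, $\eta\ne0$, $U(\zeta)$ is the only solution of $F(\zeta,\cdot)=0$ in $X^1\cap B_\zeta$, where}
\[
B_\zeta=\big\{U\in X^0:\ \|U-u(\lambda)\|_{L^4}\le K|\eta|,\ \ \|U\|_{L^\infty}\le3\big\}.
\]

\step{Proof.} We write $u=u(\lambda)$, and $\mathcal N(\zeta,\cdot)=\e g(\e,\cdot)$ with $\e=\zeta-n^2-m$. Let
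\[
a_\zeta=\partial_u\mathcal N(\zeta,u),\qquad L_\zeta h=\zeta h_{tt}-h_{xx}+mh+\Pi(a_\zeta h).
\]
We choose first $K$, then a small $\delta>0$, and then $r$. The constants $C$ may depend on the arc, but not on $K,\delta,\zeta$.

\step{Step 1. The inverse of $L_\zeta$.} Since $u$ is real and bounded, $|a_\zeta|\le C$ and $|\mathrm{Im}\,a_\zeta|\le C|\eta|$. We pair $L_\zeta h$ with $\bar h$, for $h\in X^1$. The imaginary part controls $|\eta|\,\|h_t\|_0^2$, and then the real part controls $\|h_x\|_0^2$. This gives $\|h\|_1^2\le C\|h\|_0^2+C|\eta|^{-1}\|L_\zeta h\|_{-1}\|h\|_1$, hence
\begin{equation}\label{en}
\|h\|_1\le C\|h\|_{L^4}+C|\eta|^{-1}\|L_\zeta h\|_{-1}.
\end{equation}
By Lemma 1 (i), (ii), $L_{\lambda_0}$ is injective on $X^1$. The embedding $X^1\subset L^4$ is compact, so
\[
\|h\|_{L^4}\le\delta\|h\|_1+C_\delta\|L_{\lambda_0}h\|_{-1}.
\]
Indeed, otherwise there would be a sequence bounded in $X^1$, with $\|h_k\|_{L^4}=1$ and $L_{\lambda_0}h_k\to0$, and a weak limit of it would be a non-zero element of the kernel.

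Since the arc is Lipschitz, $\|(L_\zeta-L_{\lambda_0})h\|_{-1}\le Cr\|h\|_1$. So, for $r$ small,
\[
\|h\|_{L^4}\le2\delta\|h\|_1+\delta|\eta|^{-1}\|L_\zeta h\|_{-1}.
\]
Together with \eqref{en}, for $\delta$ small, this yields
\begin{equation}\label{inv}
\|h\|_1\le\frac C{|\eta|}\|L_\zeta h\|_{-1},\qquad\|h\|_{L^4}\le\frac{C\delta}{|\eta|}\|L_\zeta h\|_{-1}.
\end{equation}
Moreover
\begin{equation}\label{ell}
|j^2-\zeta l^2|\ge C^{-1}|\eta|(l^2+j^2).
\end{equation}
Hence $L_\zeta:X^1\to X^{-1}$ is a compact perturbation of an isomorphism, and by \eqref{inv} it is invertible.

\step{Step 2. The first correction.} Let $\chi=u(\lambda+\eta)-u(\lambda)$, so that $\|\chi\|_1\le C|\eta|$. In $X^{-1}$ we have
\[
0=F(\lambda+\eta,u+\chi)=\eta\,\partial_\lambda F(\lambda,u)+L_\lambda\chi+\mathcal O(\eta^2),
\]
because the remainder is the sum of $\eta\chi_{tt}$ and of the projection of a function bounded pointwise by $C(\eta^2+\chi^2)$. Therefore
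\[
F(\zeta,u)=i\eta\,\partial_\lambda F(\lambda,u)+\mathcal O(\eta^2)=-iL_\zeta\chi+\mathcal O(\eta^2),
\]
and \eqref{inv} gives
\begin{equation}\label{first}
\|L_\zeta^{-1}F(\zeta,u)\|_1\le C|\eta| .
\end{equation}

\step{Step 3. The contraction.} The solutions in $X^1\cap B_\zeta$ are the fixed points in $B_\zeta$ of
\[
\Phi(U)=L_\zeta^{-1}\Pi\big[a_\zeta U-\mathcal N(\zeta,U)\big].
\]
Note that $\Phi(u)=u-L_\zeta^{-1}F(\zeta,u)$. For $U,U'\in B_\zeta$, the two brackets differ by at most $CK|\eta|\,\|U-U'\|_{L^4}$ in $L^2$. By \eqref{inv}, $\Phi$ has Lipschitz constant $CK\delta\le\frac12$ for the $L^4$ norm. Using \eqref{first}, for $K$ large we obtain
\[
\|\Phi(U)-u\|_{L^4}\le\tfrac34K|\eta|,\qquad\|\Phi(U)-u\|_1\le CK^2|\eta| .
\]

It remains to bound $\Phi=\Phi(U)$ in $L^\infty$. The function $\zeta\Phi_{tt}-\Phi_{xx}$ is bounded in $L^2$, so $\|\Phi\|_2\le C/|\eta|$ by \eqref{ell}. Let $S$ be the convolution with a non-negative mollifier of width $|\eta|^3$. From $H^1\subset L^8$ and $H^2\subset C^{1/2}$ we get
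\begin{align*}
\|\Phi\|_{L^\infty}&\le\|Su\|_{L^\infty}+\|S(\Phi-u)\|_{L^\infty}+\|\Phi-S\Phi\|_{L^\infty}\\
&\le2+C|\eta|^{-3/4}\|\Phi-u\|_1+C|\eta|^{3/2}\|\Phi\|_2\le\tfrac52
\end{align*}
for $r$ small. The set $B_\zeta$ is complete for the $L^4$ norm, so $\Phi$ has a unique fixed point $U(\zeta)$ in it, and $U(\zeta)\in X^2$.

\step{Step 4. Holomorphy.} The operator $\partial_uF(\zeta,U(\zeta)):X^2\to X^0$ is Fredholm of index zero by \eqref{ell}. It is injective, since the estimate of Step 3 gives $\|h\|_{L^4}\le\frac12\|h\|_{L^4}$ on its kernel. The Implicit Function Theorem gives a holomorphic branch of solutions in $X^2$ through $U(\zeta)$. Both inequalities defining $B_\zeta$ are strict at $U(\zeta)$, so near $\zeta$ this branch coincides with $U$.

Thus $U$ is holomorphic off the real axis. Setting $U=u$ on the real axis, we get a continuous map into $L^4$, which is holomorphic in the whole disc by Morera's theorem. \fine

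\section{The exceptional masses}

Let $\lambda_1<\lambda_2$ be points of $\Gg$ with $\lambda_2-\lambda_1<\frac12c_0\gamma$. Let $\Gamma$ be the circle with diameter $[\lambda_1,\lambda_2]$, and let $\zeta_\Gamma$, $r_\Gamma$ be its center and radius. As a function of $\zeta$, each $d_\zeta(l,j)$ is constant or is affine with a real zero. So the minimum of its modulus on $\Gamma$ is attained at $\lambda_1$ or $\lambda_2$, and $\Gamma\subset\Kg$.

It follows that $W(\zeta,\zeta-n^2-m)$ is defined for all $\zeta\in\Gamma$ and all $m$ in the disc
\[
\mathcal D_\Gamma=\big\{m\in\C:\ |m-(\zeta_\Gamma-n^2)|<\tfrac34c_0\gamma\big\}.
\]
We define
\[
\M_\Gamma=\Big\{m\in\mathcal D_\Gamma:\ \oint_\Gamma\zeta^k\,W(\zeta,\zeta-n^2-m)\,d\zeta=0\ \ \forall\,k\ge0\Big\}.
\]

\head{Lemma 4.} \emph{The set $\M_\Gamma$ is countable.}

\step{Proof.} By Lemma 1 the integrals are holomorphic functions of $m\in\mathcal D_\Gamma$, with values in $X^1$. If $\M_\Gamma$ is uncountable, they all vanish identically.

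Let $\Gamma'\subset\mathcal D_\Gamma$ be the circle with center $\zeta_\Gamma-n^2$ and radius $2r_\Gamma$. For $\zeta\in\Gamma$ the point $m=\zeta-n^2$, where $\e=0$, lies inside $\Gamma'$. By \eqref{taylor} and Cauchy's formula,
\[
u_\nu(\zeta)=\frac{(-1)^\nu}{2\pi i}\oint_{\Gamma'}\frac{W(\zeta,\zeta-n^2-m)}{(m-\zeta+n^2)^{\nu+1}}\,dm .
\]
For $m\in\Gamma'$, the function $\zeta\mapsto(m-\zeta+n^2)^{-\nu-1}$ is a uniform limit of polynomials on $\Gamma$. Exchanging the integrals, we find $\oint_\Gamma\zeta^ku_\nu(\zeta)\,d\zeta=0$ for all $k$ and $\nu$. So none of the rational functions $u_\nu$ has a pole in $(\lambda_1,\lambda_2)$. This contradicts Lemma 2. \fine

For each $n\ge1$ and each rational $\gamma\in(0,1]$, we choose a countable dense subset of $\Gg$. We let $\M$ be the union of $\Q$ and of all the sets $\M_\Gamma\cap\R$ with $\lambda_1,\lambda_2$ in one of these subsets. The set $\M$ is countable and depends only on $f$.

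Now let $m>0$, $m\notin\M$. Let $\lambda_0$ satisfy \eqref{l0} and be non-isolated in $\Gg$. Decreasing $\gamma$ slightly, we may assume that it is rational. Suppose that there is an arc $u$ at $\lambda_0$.

We can take $\lambda_1<\lambda_2$ in the chosen dense subset, as close to $\lambda_0$ as we wish. Then $m\in\mathcal D_\Gamma$, and $u(\lambda_k)=W(\lambda_k,\lambda_k-n^2-m)$ for $k=1,2$ by Lemma 1 (i). Every $\zeta=\lambda+i\eta\in\Gamma$ is within $\sqrt2\,|\eta|$ of $\lambda_1$ or $\lambda_2$. By Lemma 1 (iii) and the Lipschitz continuity of the arc,
\[
\|W(\zeta,\zeta-n^2-m)-u(\lambda)\|_{L^4}\le K|\eta|,
\]
with $K$ independent of $\Gamma$.

We apply Lemma 3 with this $K$, increased if necessary, and we take $\Gamma$ inside the disc $|\zeta-\lambda_0|<r$. By uniqueness, $W(\zeta,\zeta-n^2-m)=U(\zeta)$ on $\Gamma$. Cauchy's theorem gives $m\in\M_\Gamma$, which is a contradiction. Points $\lambda_0$ of this kind are provided by Proposition B (Appendix B), so we obtain:

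\head{Theorem 1.} \emph{Let $f(v)=f_3v^3+\mathcal O(v^5)$ be real, odd and analytic, with $f_3\ne0$. There is a countable set $\M$ such that, for all $m\in(0,\infty)\setminus\M$ and all $n\ge1$, the following holds, with $\rho$, $c_0$ as in Lemma 1.}

\emph{Let $\gamma\in(0,1]$, and let $\lambda_0$ be a non-isolated point of $\Gg$ with $0<|\lambda_0-n^2-m|<\frac12c_0\gamma$. Then there is no Lipschitz map $\lambda\mapsto u(\lambda)\in X^1$, defined on a neighborhood of $\lambda_0$, whose values are real solutions of \eqref{F} with $\|u(\lambda)-u_0\|_{L^\infty}\le\rho$.}

\emph{As $\gamma$ varies, such points $\lambda_0$ accumulate at $n^2+m$ from both sides.}

\section{Lyapunov families and Lindstedt series}

A \emph{Lyapunov family} of the $n$-th mode is a $C^1$ curve
\[
[0,s_0)\ni s\longmapsto(\lambda(s),V(s))\in\R\times(X^1\cap L^\infty)
\]
of real solutions of \eqref{V}, with $\lambda(0)=\omega_n^2$, $V(0)=0$ and $V'(0)=e_n$.

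Suppose that such a family exists for some $m\notin\M$. Projecting \eqref{V} on $e_n$, we get $\e\,\Pi_QV=\Pi_Qf(V)$. Hence
\[
\e(s)=\tfrac9{16}f_3s^2(1+o(1)),\qquad\frac{V(s)}{\sqrt{\e(s)/f_3}}\to u_0\ \text{ in }L^\infty\quad\text{as }s\to0 .
\]
By continuity there are arbitrarily small $s_1>0$ such that $\lambda_0=\lambda(s_1)$ is one of the points of Theorem 1.

If $\lambda'(s_1)=0$, we differentiate \eqref{V} in $s$. Since $f'(V)=\e\,\partial_ug(\e,u)$, the non-zero function $V'(s_1)$ solves the linearization of \eqref{F}, and this contradicts Lemma 1 (ii). If $\lambda'(s_1)\ne0$, we can take $\lambda$ as parameter near $s_1$. We obtain an arc at $\lambda_0$, and this contradicts Theorem 1.

For irrational $m$ the functions $u_\nu$ are regular at $\omega_n^2$. The \emph{Lindstedt series} of the $n$-th mode is the formal solution of \eqref{V}
\[
\lambda=\omega_n^2+\e,\qquad V=\sqrt{\e/f_3}\,\sum_{\nu\ge0}\e^\nu\tilde u_\nu(t,x),
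\]
obtained by expanding $\sum\e^\nu u_\nu(\omega_n^2+\e)$ in powers of $\e$. Each $\tilde u_\nu$ is a real trigonometric polynomial of degree $\mathcal O(\nu)$.

If $\|\tilde u_\nu\|_0\le C^{\nu+1}$, then $\sum\e^\nu\tilde u_\nu$ converges in $X^3$ for small $\e$. Its sum is an arc at every point $\lambda_0$ of Theorem 1 close enough to $\omega_n^2$, which is impossible for $m\notin\M$. This proves:

\head{Theorem 2.} \emph{Let $f$ and $\M$ be as in Theorem 1. For every $m\in(0,\infty)\setminus\M$ and every $n\ge1$, the $n$-th normal mode of \eqref{kg} has no Lyapunov family, and its Lindstedt series has radius of convergence zero:}
\[
\limsup_{\nu\to\infty}\|\tilde u_\nu\|_{L^2}^{1/\nu}=+\infty .
\]

\noindent\textbf{\emph{Remark.}} The exceptional set cannot be omitted. For any $m_0>0$, the choice $f(v)=m_0(\sin v-v)$, $m=m_0$ gives the sine-Gordon equation, whose one-gap standing waves form Lyapunov families, see \cite{BK}. Our argument does not decide whether a prescribed mass is exceptional, and it does not exclude families which are merely continuous.

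\section{Appendix A. The higher order terms}

We use the notation of section 4. If $J$ contains no pole, each $G_N$ with $N$ large is determined by the previous coefficients. We estimate its order by counting the divisors which are not units, in the spirit of Siegel \cite{Si}.

Recall that a valuation extends to any algebraic extension. It extends to a field of rational functions by Gauss' rule: the order of a polynomial is the least order of its coefficients.

\head{Proposition A.} \emph{Suppose that no $c_{ab}$ has a pole in the open interval $J$. Let $\xi\in(0,1)$, with $\big(\frac{1+\xi}{1-\xi}\big)^2\in J$. For every large prime $p$ there is a valuation of $\mathbb K$ with $\ord p=1$ and}
\[
\ord G_M>-\frac{M-3}2\qquad\text{\emph{for} }5\le M\le(1+\xi)p+1 .
\]

\step{Proof.} Put $\hat G_M=M!\,G_M$, $E=15000$ and $\phi(x)=\min(x,E)$. We prove by induction that
\begin{equation}\label{ind}
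3\ord\hat G_M+M-1\ge\phi(M-1)\qquad\text{for }3\le M\le(1+\xi)p+1 .
\end{equation}
This gives $\ord\hat G_M\ge-(M-5)/3$ for $M\ge5$. The Proposition follows, because $\ord M!$ is $0$ for $M<p$ and $1$ for $p\le M<2p$.

\step{Step 1. The first coefficients.} We fix $\xi<\xi_1<\xi_2<1$, with $\xi_2$ close to $\xi$. There is $N_0>4E$ such that, for every odd $N>N_0$, more than $20E^2$ pairs $(a,b)$ satisfy
\begin{equation}\label{pairs}
a+b=N,\qquad\xi_1\le b/a\le\xi_2,\qquad a-b\ge3,\qquad\mu_{ab}\in J .
\end{equation}
We fix a transcendence basis of $\mathbb K$ over $\Q$. We extend the $p$-adic valuation by Gauss' rule to the field which it generates, and then to $\mathbb K$. For large $p$, the minimal polynomials of $\hat G_M$, $M\le N_0$, have integral coefficients. So these $\hat G_M$ are integral, and \eqref{ind} holds for $M\le N_0$.

Now let $N$ be odd, $N_0<N\le(1+\xi)p+1$, and assume \eqref{ind} for $M<N$.

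\step{Step 2. Choice of $(a,b)$.} For $p$ large, every pair \eqref{pairs} has $0<b<a<p$. Put $l=a-b$. The numbers $N\pm1$, $l\pm1$ are even and lie in $(0,2p)$. Hence $\mu_{ab}$ and $\mu_{ab}-1=4ab/(l^2-1)$ are units.

A \emph{site} is a pair $k=(a',b')$, $0\le a'\le a$, $0\le b'\le b$, whose size $|k|=a'+b'$ is odd, with $3\le|k|<N$. Put $l_k=a'-b'$. Then
\begin{equation}\label{int}
(l^2-1)\Delta_{\mu_{ab}}(k)=(N^2-1)(l_k^2-1)-(|k|^2-1)(l^2-1)
\end{equation}
is an integer of modulus less than $N^4<p^5$. We call $k$ \emph{singular} if $p$ divides this integer.

We regard \eqref{int} as a polynomial in $l$ modulo $p$, of degree at most $2$. For fixed $k$ with $|k|\le E$, its leading coefficient is not zero. For $k=(a,b)-h$, with $h$ fixed and $0<|h|\le2E$, the coefficients of $l^2$ and $l$ are $|h|(N+|k|)$ and $-2(l-l_k)(N^2-1)$. They both vanish only for the site $k_*$ given by $l_{k_*}=l$, $|k_*|=2p-N$. If this site exists, then
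\begin{equation}\label{star}
N-|k_*|\ge4,\qquad\ord\Delta_{\mu_{ab}}(k_*)=\ord(N^2-|k_*|^2)=1 .
\end{equation}
The non-zero polynomials have at most $20E^2$ roots altogether, and the values of $l$ in \eqref{pairs} are distinct modulo $p$. So we can fix $(a,b)$ such that
\begin{equation}\label{clear}
E<|k|<N-2E\qquad\text{for every singular site }k\ne k_* .
\end{equation}

The map $k\mapsto(l_k,|k|)$ modulo $p$ is injective on the sites. It sends the singular ones into the non-degenerate conic $\mu_{ab}x^2-y^2\equiv\mu_{ab}-1$. If $k$ and $k+h$ are singular and $0<|h|<15$, the difference of the two equations puts the image of $k$ on a line which depends only on $h$. Therefore
\begin{equation}\label{two}
\text{for each such $h$, at most two sites $k$ have $k$ and $k+h$ singular.}
\end{equation}

\step{Step 3. The formula for $\hat G_N$.} We write $[G(c)]_{ab}=\hat G_N/(a!\,b!)+H(\mu)$. Since $J$ contains no pole, $H$ is regular at $\mu_{ab}$, and \eqref{rec} gives $\hat G_N=-a!\,b!\,H(\mu_{ab})$.

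Some divisors in $H$ may vanish at $\mu_{ab}$. To include this case, we put $\mu=\mu_{ab}+p^5X$ and extend the valuation to $\mathbb K(X)$ by Gauss' rule. We have
\[
\Delta_\mu(k)=\Delta_{\mu_{ab}}(k)+p^5(l_k^2-1)X .
\]
If $\Delta_{\mu_{ab}}(k)\ne0$, its order is at most $4$, and $\Delta_\mu(k)$ has the same order. Otherwise $l_k\ne\pm1$, so $l_k^2-1$ is a unit and $\ord\Delta_\mu(k)=5$. As $H$ is regular at $X=0$, it is a polynomial in $X$ divided by a product of divisors of the first kind. Hence
\[
\ord\hat G_N=\ord H(\mu_{ab})\ge\ord H .
\]

We expand $H$ by iterating \eqref{rec}. The multinomial expansion of $c^M/M!$ has denominators which are factorials of multiplicities. Each multiplicity that occurs is at most $a<p$. So $H$ is a combination, with integral coefficients, of terms
\[
\prod_{\beta}\hat G_{M_\beta}\ \prod_{\beta\ne\text{root}}\Delta_\mu(k_\beta)^{-1}.
\]
Here $\beta$ runs over the nodes of a rooted tree with $a$ leaves $z$ and $b$ leaves $w$; the leaves are not counted as nodes. The node $\beta$ has $M_\beta$ children, $3\le M_\beta<N$, and $k_\beta$ counts the leaves of each type below it.

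We have $\sum(M_\beta-1)=N-1$. By the inductive hypothesis, \eqref{ind} holds for $M=N$ if every tree satisfies
\begin{equation}\label{S}
\Sigma:=\sum_\beta\phi(M_\beta-1)-3\sum_{\beta\ne\text{root}}\ord\Delta_\mu(k_\beta)\ \ge\ E .
\end{equation}

\step{Step 4. Proof of \eqref{S}.} A non-root node is called singular if its site is. Each singular node costs at most $15$ in \eqref{S}, and the other nodes cost nothing.

Suppose first that a node has site $k_*$, and that $N-|k_*|<E$. By \eqref{clear}, the nodes outside its subtree are not singular. By \eqref{star} they contribute at least $4$, while this node costs $3$. So it suffices to prove \eqref{S} for the subtree. Thus in all cases we may assume that the root has size $N'\ge N-E$, and that
\[
E<|k_\beta|\le N'-E\qquad\text{for every singular node }\beta .
\]

We cut the tree just above each singular node. The \emph{weight} of a piece is the sum of $M_\beta-1$ over its nodes. Since $\phi$ is subadditive, a piece of weight $x$ contributes at least $\phi(x)$ to the first sum in \eqref{S}. If there is no cut, $\Sigma\ge\phi(N'-1)=E$.

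Otherwise, each piece which does not contain the root has exactly one singular node, at its top. These pieces are of three kinds.

Case 1: no piece hangs from it. Its weight is $|k|-1\ge E$, where $k$ is the site of its top. Let $Z\ge1$ be the number of these pieces.

Case 2: at least two pieces hang from it. There are at most $Z-1$ such pieces.

Case 3: exactly one piece hangs from it. Its weight is $|h|$, where $h$ is the difference of the two top sites. If $|h|\ge15$, the piece pays for its own singular node. The pieces of this kind form at most $2Z-1$ maximal chains, and along a chain the sites are distinct. There are $119$ vectors $h$ with non-negative entries and $0<|h|<15$. By \eqref{two}, each chain has at most $238$ pieces with $|h|<15$.

If $x_0$ is the weight of the piece containing the root, we obtain
\[
\Sigma\ge\phi(x_0)+ZE-15\cdot239\,(2Z-1)\ge\phi(x_0)+\tfrac12ZE .
\]
This proves \eqref{S} when $Z\ge2$. When $Z=1$, exactly one piece hangs from the root piece, with top site $k$, and $x_0=N'-|k|\ge E$. So \eqref{S} holds again. \fine

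\section{Appendix B. Small divisors}

\head{Proposition B.} \emph{Let $m>0$ be irrational. On each side of $n^2+m$, and arbitrarily close to it, there is a point $\lambda_0$ which, for some $\gamma\in(0,1]$, is non-isolated in $\Gg$ and satisfies \eqref{l0}.}

\step{Proof.} Let $I_0$ be one of the intervals $\omega_n\pm[\delta,2\delta]$, and let $\gamma=A\delta$. We fix $A$ so large that, for all small $\delta$,
\[
0<|\omega^2-n^2-m|<\tfrac12c_0\gamma\qquad\forall\,\omega\in I_0 .
\]
It suffices to show that, for all small $\delta$, uncountably many $\omega\in I_0$ have $\omega^2\in\Gg$.

For $l=0,1$ the conditions defining $\Gg$ hold on all of $I_0$. For $l\ge2$ let
\[
B_{lj}=\{\omega\in I_0:\ |d_{\omega^2}(l,j)|<\gamma\}.
\]
This is an interval of length at most $2\gamma/l^2$. With a constant $C$ depending only on $m,n$, we have
\begin{equation}\label{near}
|\omega-j/l|\le C/l^2\qquad\forall\,\omega\in B_{lj}.
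\end{equation}

We fix $R$ large in terms of $C$. For $k\ge1$ we put $L_k=R^{k-1}/\delta$ and $\ell_k=R^{-1}L_k^{-2}$. We construct nested closed intervals $I_k$ of length $\ell_k$ such that

(a) $I_k$ meets no $B_{lj}$ with $l\le L_k$;

(b) every fraction with denominator at most $L_k/\sqrt R$ has distance greater than $C/L_k^2$ from $I_k$.

At every stage there will be two disjoint choices for $I_k$. This gives uncountably many points as required.

\step{The first interval.} By \eqref{near}, for each $l\le L_1$ at most $C+2$ sets $B_{lj}$ are non-empty. Since $m$ is irrational, $d_{\omega_n^2}(l,j)\ne0$ for $l\ge2$. So, given $l_0$, all the $B_{lj}$ with $l\le l_0$ are empty when $\delta$ is small. Condition (a) then removes a total length at most $2(C+2)A\delta/l_0\le\delta/4$, for $l_0$ large.

The fractions in (b) are at least $R\delta^2$ apart. At most $2/(R\delta)$ of them are relevant, and they remove a total length at most $4C\delta/R\le\delta/4$. Altogether we remove at most $(C+3)/\delta$ intervals. What remains has a component of length at least $\delta^2/(2C+8)>3\ell_1$.

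\step{From $I_k$ to $I_{k+1}$.} Fix $\bar\omega\in I_k$, and consider the pairs $(l,j)$ with $L_k<l\le L_{k+1}$ and $B_{lj}\cap I_k\ne\emptyset$. By \eqref{near} they lie in the parallelogram
\[
0\le l\le L_{k+1},\qquad|l\bar\omega-j|\le(C+1)/L_k,
\]
whose area is $2(C+1)R$. If they are not all on one line through the origin, Pick's formula bounds their number by $4(C+1)R+2\le R^{3/2}$. Otherwise they are multiples of one primitive vector. By \eqref{near} and (b), its first entry exceeds $L_k/\sqrt R$, so again there are at most $R^{3/2}$ pairs. Thus condition (a) removes a total length at most $2\gamma R^{5/2}\ell_k\le\ell_k/4$, for $\delta$ small.

The fractions with denominator at most $L_{k+1}/\sqrt R$ are at least $\ell_k$ apart. So condition (b) removes at most three intervals, each of length $2C\ell_k/R$. What remains of $I_k$ has a component of length at least
\[
\frac{\ell_k}{2(R^{3/2}+4)}>\frac{3\ell_k}{R^2}=3\ell_{k+1}.
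\]
This component contains two disjoint choices for $I_{k+1}$. \fine

\end{document}
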